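\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\ad}{ad}

\title{Zariski density of trianguline points in characteristic $p$}
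\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that trianguline representations with coefficients in local fields of characteristic $p$ are Zariski dense in the special fibre of a local Galois deformation ring. The same holds with fixed determinant. The argument is local, and it applies to every odd prime $p$, every $p$-adic field and every residual representation. The infinite fern, which is unavailable in characteristic $p$, is replaced by a continued fraction algorithm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, let $F/\Q_p$ be an extension of degree $n$, and let $\rhobar\colon G_F\to\GL_d(\F)$ be a continuous representation over a finite field of characteristic $p$. Write $R$ for the special fibre of the framed deformation ring of $\rhobar$. If $L$ is a finite extension of $\F((t))$, a local $\F$-algebra map $x\colon R\to\cO_L$ gives a representation $\rho_x\colon G_F\to\GL_d(L)$. We call $x$ \emph{trianguline} if the $(\varphi,\Gamma)$-module of $\rho_x$ over the Robba ring is a successive extension of modules of rank one.

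\begin{theorem}\label{main}
The trianguline points are Zariski dense in $\Spec R$.
\end{theorem}

In other words, an element of $R$ killed by every trianguline $x$, for every $L$, is nilpotent.

Such representations occur at the boundary of eigenvarieties, and Theorem \ref{main} settles the local density problem of Gouv\^ea--Mazur type at that boundary. It cannot be obtained by reducing crystalline deformation spaces modulo $p$, because their special fibres all lie in one closed subset of $\Spec R$ of codimension $nd(d+1)/2$, see \cite{EG}. The infinite fern does not carry over either. It rests on the $d!$ triangulations of a generic crystalline representation. In characteristic $p$ a nonzero map between $(\varphi,\Gamma)$-modules of rank one is an isomorphism, and a triangulation with nonsplit consecutive extensions is unique.

The proof has two parts. In Section \ref{sec:lifts} we construct a trianguline lift of $\rhobar$ whose weights are in general position. We start from a curve in the reduced Emerton--Gee stack and then move the weights.

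The main part shows that trianguline points are dense near such a lift. The $(\varphi,\Gamma)$-module of a nearby representation has a stable flag away from $N=nd(d-1)/2$ orbits of small discs. It is trianguline as soon as this flag extends meromorphically over the discs. On each disc the flag solves a Riccati equation, which we expand in a continued fraction. Termination after $\ell$ steps is one analytic equation $u+K_\ell=0$ on the deformation space. We prove that $K_\ell$ never vanishes, while $K_{p^h}\to0$. Thus every disc supplies infinitely many hypersurfaces. Choosing one for each orbit of discs and intersecting gives a family of trianguline representations, and these families together are dense.

Let $R^1$ be the quotient of $R$ on which the determinant is equal to $\det\rhobar$. A twisting argument taken from \cite{BIP2} gives the following variant.

\begin{theorem}\label{maindet}
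The trianguline points of $\Spec R^1$ are Zariski dense in $\Spec R^1$.
\end{theorem}

We turn to earlier work. The infinite fern is due to Gouv\^ea and Mazur \cite{GM}. In characteristic zero, local density theorems were proved by Colmez \cite{Col} and Kisin \cite{Kis} in dimension two, and extended by Chenevier \cite{Che}, Nakamura \cite{Nak} and Iyengar \cite{Iye}. B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP2} removed all hypotheses. As in their argument, we combine the construction of one good lift with a local density statement and the description of irreducible components in \cite{BIP1}.

Points of characteristic $p$ were added to eigenvarieties by Andreatta--Iovita--Pilloni \cite{AIP} and Johansson--Newton \cite{JN}, following an idea of Coleman. Bellovin \cite{Bel1,Bel2,Bel3} developed $(\varphi,\Gamma)$-modules in this setting and showed that the boundary points of the eigencurve are trianguline. The closest result to ours is the halo theorem of Liu--Wan--Xiao \cite{LWX}. It produces infinitely many boundary components of the eigencurve, and so makes Theorem \ref{main} plausible when $N=1$, that is, for $d=2$ and $F=\Q_p$. For that group Bao \cite{Bao} proves a density statement of another kind, about the non-reduced special fibres of crystalline deformation rings. We know of no earlier density theorem for trianguline points of characteristic $p$. The method does not cover $p=2$, where the discs of Section \ref{sec:discs} fail to be disjoint.

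\subsection{Notation and results used}\label{notation}

By \cite{BIP1}, $R$ is a complete intersection of dimension $d^2(n+1)$ with irreducible spectrum, and $R^1$ is a domain of dimension $(d^2-1)(n+1)$.

We enlarge $L$ whenever convenient. Let $\fX$ be the rigid generic fibre of $\operatorname{Spf}(R\hot_\F\cO_L)$. It is equidimensional of dimension $d^2(n+1)$, and $R\to\cO(S)$ is flat for every affinoid open $S\subset\fX$, by \cite[Lemma 7.1.9]{dJ}. The completed local ring at $x\in\fX(L)$ classifies framed deformations of $\rho_x$ to Artinian local $L$-algebras.

Put $E_0=\F_p((X))$ and $Z=1+X$. We have $\varphi(X)=X^p$, and $a\in\Z_p^\times$ acts by $Z\mapsto Z^a$. Let $F_\infty=F(\mu_{p^\infty})$ and $\Gamma=\Gal(F_\infty/F)\subset\Z_p^\times$. The field of norms $E_F$ of $F_\infty$ is a finite separable extension of $E_0$. It defines a finite \'etale cover $\cY_F$ of the punctured disc $0<|X|<1$ over $L$, with $L$-linear actions of $\varphi$ and $\Gamma$. The Robba ring $\cR$ consists of the functions on $\cY_F$ defined for $|X|$ close to $1$. A $(\varphi,\Gamma)$-module over an affinoid $S$ is a vector bundle $D$ on $S\times\cY_F$, defined for $|X|$ close to $1$, with an isomorphism $\varphi^*D\cong D$ and a commuting continuous action of $\Gamma$.

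We view characters of $G_F$ as characters of $F^\times$. We write $\omega$ for the mod $p$ cyclotomic character, and $\unr(\alpha)$ for the unramified character of $F^\times$ with value $\alpha$ on uniformizers. The following results are due to Bellovin \cite{Bel1,Bel2}.

\begin{itemize}
\item[(B1)] There is an exact tensor functor $V\mapsto D(V)$ from families of representations of $G_F$ to $(\varphi,\Gamma)$-modules. It commutes with base change and identifies the two cohomology theories.
\item[(B2)] The cohomology of a $(\varphi,\Gamma)$-module is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. Over $L$ one has $h^0-h^1+h^2=-n\operatorname{rank}D$ and $H^2(D)^\vee=\Hom(D,\cR(\omega))$.
\item[(B3)] The modules of rank one over $L$ are the pairwise non-isomorphic modules $\cR(\delta)$ attached to continuous characters $\delta\colon F^\times\to L^\times$.
\end{itemize}

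By (B1) in degrees $0$ and $1$, every deformation of $D(\rho_x)$ over an Artinian local $L$-algebra comes from a deformation of $\rho_x$.

In characteristic $p$ the equation $Z^a=Z$ with $a\neq1$ forces $Z=1$. Hence \emph{no open subgroup of $\Gamma$ has a finite orbit on $\cY_F$}. Since $\varphi$ permutes the components of $\cY_F$ transitively, a nonzero $(\varphi,\Gamma)$-invariant section of a module over $L$ therefore vanishes nowhere.

\section{Trianguline lifts with generic weights}\label{sec:lifts}

We write a triangulation as $0=D_0\subset\dots\subset D_d=D$, with $D_i/D_{i-1}\cong\cR(\delta_i)$. Let $\Gamma^{\rm cyc}$ be the Galois group of the cyclotomic $\Z_p$-extension of $F$.

\begin{definition}
A triangulation has \emph{generic weights} if $\delta_i=\unr(\alpha_i)\chi_i\eta_i$, where the $\chi_i$ have finite order and the $\eta_i$ are characters of $\Gamma^{\rm cyc}$ with the following property. For one, equivalently every, $g\ne1$ in $\Gamma^{\rm cyc}$, the number
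\[
|\eta_1(g)^{c_1}\cdots\eta_d(g)^{c_d}-1|
\]
is nonzero and independent of $(c_i)\in\Z_p^d\setminus p\Z_p^d$.
\end{definition}

For example, this holds if $\eta_i(g)=1+\theta_it^h$, where the $\theta_i\in\overline\F_p$ are linearly independent over $\F_p$.

Let $\mathcal P$ be the ring of functions on $\cY_F$ that are meromorphic at $X=0$. By Lazard's theorem it is a finite product of B\'ezout domains. It is contained in $\cR$ and in $\mathcal E=L((X))\otimes_{E_0}E_F$.

\begin{lemma}\label{threerings}
Let $M$ be a finite projective $\mathcal P$-module with an isomorphism $\varphi^*M\cong M$. Then $M$, $M\otimes\cR$ and $M\otimes\mathcal E$ have the same $\varphi$-invariants.
\end{lemma}

\begin{proof}
Restricting scalars, we may assume that $F=\Q_p$. An invariant vector satisfies $v(X)=B(X)v(X^p)$ with $B$ invertible over $\mathcal P$. Choose $h$ such that $B^{\pm1}$ have norm at most $s^{-h}$ on the circle $|X|=s$, for all small $s$.

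Suppose that $v$ has entries in $\cR$. The equation $v(X^p)=B^{-1}v(X)$ extends $v$ to the punctured disc and gives $|v|_{s^p}\le s^{-h}|v|_s$ for small $s$. Iterating shows that $v$ has a pole of order at most $h$.

Suppose that $v$ has entries in $L((X))$. Subtract a Laurent polynomial to get a vector $v'$ divisible by $X^m$, where $(p-1)m>h$. Then $g=v'-B\varphi(v')$ has entries in $\mathcal P$ and is divisible by $X^m$. The series $v'=\sum_j(B\varphi)^jg$ converges $X$-adically and also on a small disc. The equation $v=B\varphi(v)$ then extends $v$ to the whole punctured disc.
\end{proof}

Let $\mathrm{ur}\in H^1(G_F,\F_p)$ be a nonzero unramified class. Recall that $\xi\in H^1(G_F,\omega)$ is \emph{tr\`es ramifi\'ee} exactly when $\xi\cup\mathrm{ur}\ne0$. We use the same term for classes in $H^1(\cR(\omega))=H^1(G_F,\omega)\otimes L$.

\begin{proposition}\label{firstlift}
There is a lift $\rho\colon G_F\to\GL_d(\cO_L)$ of $\rhobar$, for some $L$, and a triangulation of $D(\rho)$ such that:
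\begin{enumerate}
\item $\delta_i=\unr(\alpha_i)\chi_i$ with $\chi_i$ of finite order;
\item the class $\xi_i$ of the extension $D_i/D_{i-2}$ is nonzero;
\item if $\delta_{i-1}/\delta_i=\omega$, then $\xi_i$ is tr\`es ramifi\'ee.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following facts from \cite[\S5.5 and Theorem 6.5.1]{EG}. The reduced stack $\mathcal X_{d,\rm red}$ of \'etale $(\varphi,\Gamma)$-modules is algebraic and of finite type. Over $\overline\F_p$ it has a dense open substack $\mathcal U$ whose closed points are successive extensions of characters satisfying (2) and (3). A family in $\mathcal U$ over an integral scheme of finite type is, over a dense open subscheme, a successive extension of unramified twists of constant characters.

After enlarging $\F$, choose a smooth connected affine curve $\mathcal C\to\mathcal X_{d,\rm red}$ that meets $\mathcal U$ and has a rational point mapping to $\rhobar$. Let $\cO_L$ be the completed local ring at this point. The family gives a lift $\rho$ over $\cO_L$. It also gives an \'etale module over $\cO_L[[X]][1/X]\otimes_{E_0}E_F$, and hence a module $M$ over $\mathcal P$. By uniqueness of overconvergent descent \cite[Proposition 1.2.7]{Ked}, we have $D(\rho)=M\otimes\cR$.

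Over a dense open $\Spec A\subset\mathcal C$ the family has a filtration with characters $\delta_i$ as in (1), where $\alpha_i\in A^\times\subset L^\times$. So does $M\otimes\mathcal E$. The Pl\"ucker vector of its $i$th step is an invariant vector of $\bigwedge^iM\otimes\mathcal E$ twisted by $(\delta_1\cdots\delta_i)^{-1}$. By Lemma \ref{threerings} it is defined over $\mathcal P$. It vanishes nowhere on $\cY_F$, so it is unimodular. Thus the filtration descends to $M$, and it triangulates $D(\rho)$.

Suppose that (2) or (3) fails. Then $\xi_i-\sum\beta_l\xi'_l=0$ with $\beta_l\in L$, where the $\xi'_l$ are peu ramifi\'ees classes defined over $\F_p$; in case (2) the sum is empty. By Lemma \ref{threerings} the corresponding extension splits over $\mathcal P$, hence over $\mathcal E$. This is a system of linear equations over $\operatorname{Frac}A$ in the $\beta_l$ and the Laurent coefficients of the splitting, each equation having finitely many terms. Applying a $\operatorname{Frac}A$-linear retraction $L\to\operatorname{Frac}A$ gives a solution over $\operatorname{Frac}A$. The $\varphi$-equation expresses all but finitely many coefficients in terms of earlier ones, so this solution is defined over some $A[1/f]$. Specializing at a closed point contradicts the choice of $\mathcal U$.
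\end{proof}

\begin{proposition}\label{lift}
For some $L$ there is a point $x\in\fX(L)$ such that $D(\rho_x)$ has a triangulation with generic weights.
\end{proposition}

\begin{proof}
Take $\rho$ as in Proposition \ref{firstlift}. A nonzero map between modules of rank one is an isomorphism. So by (2), every map from a module of rank one to $D/D_{i-1}$ lands in $D_i/D_{i-1}$. Dually, every map from $D_{i-1}$ to a module of rank one kills $D_{i-2}$. With (B2) this gives
\begin{equation}\label{uniserial}
h^0\bigl((D/D_{i-1})(\delta_i^{-1})\bigr)=1,\qquad
H^2\bigl(D_{i-1}(\delta_i^{-1})\bigr)\xrightarrow{\sim}H^2\bigl(\cR(\delta_{i-1}/\delta_i)\bigr).
\end{equation}

Let $\mathcal T$ be the space of tuples $\delta_i'=\unr(\alpha_i')\chi_i\eta_i$. We cut out a closed subspace $Y$ of a small neighbourhood of $y=(\rho,(\delta_i))$ in $\fX\times\mathcal T$ in $d$ steps. Suppose that $D_{i-1}$ has been extended to the family. Represent the cohomology of $(D/D_{i-1})(\delta_i'^{-1})$ by a complex that is minimal at $y$. Its term in degree $0$ has rank one, and we impose the vanishing of its first differential. On the resulting subspace we get a section. After shrinking, it vanishes nowhere on a closed fundamental annulus for $\varphi$, hence nowhere, and it defines $D_i$. By construction, the completion of $Y$ at $y$ classifies framed deformations of $\rho$ with a lift of the triangulation having characters in $\mathcal T$.

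We claim that the map $(\eta_i)$ from $Y$ to the space of $d$-tuples of characters of $\Gamma^{\rm cyc}$ is smooth at $y$. Consider a small extension $B\to B/I$, a point of $Y$ over $B/I$, and lifts of the $\eta_i$ to $B$. Suppose that $D_{i-1}$ has been lifted, and choose a lift of $\alpha_i'$. The obstruction to lifting $D_i$ lies in $H^2(D_{i-1}(\delta_i^{-1}))\otimes I$. By \eqref{uniserial}, this $H^2$ vanishes unless $\delta_{i-1}/\delta_i=\omega$, and then it is a line. Multiplying $\alpha_i'$ by $1+\epsilon$, with $\epsilon\in I$, changes the obstruction by a nonzero constant times $(\xi_i\cup\mathrm{ur})\otimes\epsilon$. By (3) we can make it vanish. The resulting module over $B$ comes from a Galois representation, which proves the claim.

The image of $Y$ therefore contains a neighbourhood of the trivial tuple, and every such neighbourhood contains generic tuples.
\end{proof}

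\section{A Riccati equation}\label{sec:riccati}

Let $\pi\in L$ with $0<|\pi|<1$. Let $\gamma$ be an automorphism of the disc $|\zeta|<1$ which has no periodic points and is given by a polynomial $\gamma(\zeta)\in\zeta+\pi^6\cO_L[\zeta]$. If $\cA$ is a $\pi$-adically complete $\cO_L$-algebra, then $\gamma$ acts on $\cA[[\zeta]]$ as $1+\pi^6\nabla$, where the operator $\nabla$ is given by Taylor's formula. For $f,g\in\cA[[\zeta]]$ put
\begin{equation}\label{PQ}
Q=1+\pi g,\qquad P=Q+\pi^4(\zeta+\pi f).
\end{equation}
For $u\in\cA$ we consider the equation
\begin{equation}\label{ric}
w\,\gamma(w)+P\,\gamma(w)-Q\,w=u.
\end{equation}
We treat it by the classical method of Euler and Laguerre, in which each step of a continued fraction produces another equation of the same shape.

\begin{proposition}\label{riccati}
There are elements $K_\ell\in\pi^{10}\cA$ for $\ell\ge1$, functorial in $(\cA,f,g)$, such that $K_{p^h}\in\pi^{p^h}\cA$ for all $h$. If $\cA$ is the ring of integers of a finite extension of $L$, then:
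\begin{enumerate}
\item for $u=-K_\ell$, equation \eqref{ric} has a solution $w\in\operatorname{Frac}\cA[[\zeta]]$ with $|w|=|\pi^4\zeta|$ at every point of $|\pi|<|\zeta|<1$;
\item $K_\ell\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We look for $s=\pi^4\sigma$ with $\sigma=-\zeta-\pi f+\pi^2\epsilon$ and $\epsilon\in\cA[[\zeta]]$. Since $P+s=Q+\pi^6\epsilon$, we have
\[
s\,\gamma(s)+P\gamma(s)-Qs=\pi^{10}\bigl(Q\nabla\sigma+\epsilon\,\gamma(\sigma)\bigr).
\]
This equals a constant $-\kappa=-\pi^{10}\kappa'$ provided that
\[
\zeta\epsilon-\kappa'=Q\nabla\sigma+\epsilon\,(\gamma(\sigma)+\zeta).
\]
The left side is a bijection $\cA[[\zeta]]\oplus\cA\to\cA[[\zeta]]$. The right side is a $\pi$-adic contraction in $\epsilon$. So there is a unique solution $(\epsilon,\kappa')$, and it is functorial.

Set $Q_1=P+s$ and $P_1=Q-\gamma(s)$. These have the form \eqref{PQ}, with
\begin{equation}\label{step}
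g_1=g+\pi^5\epsilon,\qquad f_1=f-2\pi\epsilon-\pi^5\nabla\sigma.
\end{equation}
Put $u_1=u+\kappa$. The substitution $w=s+y$ turns \eqref{ric} into
\[
y\,\gamma(y)+Q_1\gamma(y)-P_1y=u_1.
\]
If $w_1$ is an invertible solution of \eqref{ric} for $(P_1,Q_1,u_1)$, then $y=u_1/w_1$ satisfies this equation. Iterate the construction to obtain $s_j$ and $\kappa_j$ for $j\ge0$, and define
\[
K_\ell=\kappa_0+\dots+\kappa_{\ell-1}.
\]

To estimate $K_{p^h}$ we may take for $\cA$ the $\pi$-adic completion of the polynomial ring over $\cO_L$ on the coefficients of $f$ and $g$. Then $(f,g)\mapsto(f_1,g_1)$ defines an $\cO_L$-algebra endomorphism $\Sigma$ of $\cA$, and $\kappa_j=\Sigma^j\kappa_0$ by functoriality. By \eqref{step}, $(\Sigma-1)\cA\subset\pi\cA$. As $\cA$ has characteristic $p$,
\[
K_{p^h}=(1+\Sigma+\dots+\Sigma^{p^h-1})\kappa_0=(\Sigma-1)^{p^h-1}\kappa_0\in\pi^{p^h}\cA.
\]

For (1), put $u_j=u+K_j$, so that $u_\ell=0$. Define $w_{\ell-1}=s_{\ell-1}$ and $w_{j-1}=s_{j-1}+u_j/w_j$. On $|\pi|<|\zeta|<1$ we have $|s_j|=|\pi^4\zeta|$ and $|u_j|\le|\pi|^{10}<|\pi^4\zeta|^2$. By descending induction $|w_j|=|\pi^4\zeta|$ there, and $w=w_0$ is the required solution.

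For (2), suppose that $K_\ell=0$ and take $w$ as in (1). Its absolute value shows that $w$ has one more zero than poles in the open disc. So $v=1/w$ has a finite nonempty set of poles. But $Q\gamma(v)-Pv=1$ with $P$ and $Q$ units, so this set is stable under $\gamma$. This contradicts the absence of periodic points.
\end{proof}

\section{Equations for trianguline points}\label{sec:discs}

Fix $x\in\fX(L)$ and a triangulation of $D(\rho_x)$ with generic weights. Let $S$ be an affinoid neighbourhood of $x$, and let $D$ be the $(\varphi,\Gamma)$-module over $S$.

\subsection{Critical discs}

Let $F'/F$ be a finite abelian extension on which the $\chi_i$ become trivial. The abelian group $\cG=\Gal(F'_\infty/F)$ acts on $\cY=\cY_{F'}$. We pull all modules back to $\cY$. By Galois descent, $(\varphi,\Gamma)$-submodules correspond to subbundles stable under $\varphi$ and $\cG$. The module $\cR(\delta_i)$ acquires a basis on which $\cG$ acts by $\chi_i\eta_i$.

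Let $q=p^m$ be large. In a fixed open subgroup of $\cG$ isomorphic to $\Z_p$, let $\gamma$ be the element with cyclotomic character $1+q$. The $\chi_i$ have order prime to $p$, so $\chi_i(\gamma)=1$. Put
\[
\lambda_i=\eta_i(\gamma),\qquad\lambda_{kl}=\lambda_k/\lambda_l,\qquad\tau=|\lambda_1-1|,\qquad r=\tau^{19/20}.
\]
Choose $\pi$ with $|\pi|^{10}=\tau^q$. We enlarge $L$ so that it contains $\pi$ and so that all radii and discs below are defined over $L$. Let $J\subset\cY$ be the locus $r^p\le|X|\le r$. Note that $\tau^p<r^p<\tau<r$, and that on $J$
\begin{equation}\label{move}
|\gamma(Z)-Z|=|X|^q\le|\pi|^{19/2}.
\end{equation}

For $m$ large we have $|\pi|^4<r^p$. Moreover, $J$ splits geometrically over every disc of radius $|\pi|^4$ in the annulus below it, and $\gamma$ preserves each sheet. To see this, write $E_{F'}=E_0(\theta)$ with $\theta$ integral, and let $C_0$ be the $X$-adic order of its discriminant. By Hensel's lemma the cover splits over discs of radius less than $|X|^{2C_0+1}$. On each sheet $\theta$ varies by less than $|X|^{C_0}$, while its values on different sheets differ by at least $|X|^{C_0}$. Finally $\gamma(\theta)-\theta\in X^{C_0+1}\F_p[[X]][\theta]$ for $m$ large.

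For $i<j$ and $0<e<q$ prime to $p$, put $z=\lambda_{ij}Z^e-1$. The locus $|z|\le|\pi|^4$ is a disc inside the circle $|X|=\tau$. Since the weights are generic, the centres of any two of these discs are at distance at least
\begin{equation}\label{separate}
\tau^{q/p}\ge|\pi|^{10/3}>|\pi|^4.
\end{equation}
Here we use $p\ge3$. A \emph{critical disc} of type $(i,j,e)$ is a sheet $\Omega$ of $\cY$ above this locus. We have $\cO(\Omega)=L\langle\zeta\rangle$ with $z=\pi^4\zeta$. The formula
\[
\gamma(z)-z=(1+z)\bigl(\lambda_{ij}^{-q}(1+z^q)-1\bigr)
\]
shows that $\gamma$ satisfies the hypotheses of Section \ref{sec:riccati}.

The group $\cG$ permutes the critical discs. An element that fixes one has cyclotomic character $1$ modulo $q$, and $\Gal(F'_\infty/F_\infty)$ acts freely on the sheets. So each stabilizer is $\gamma^{\Z_p}$. For each pair $i<j$ the number of orbits is therefore
\[
\frac{[\Z_p^\times:1+q\Z_p]\,[F'_\infty:\Q_p(\mu_{p^\infty})]}{[\Gamma:1+q\Z_p]\,[F'_\infty:F_\infty]}=n.
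\]
Fix a set $\mathcal I$ of representatives for all the orbits. It has $N=nd(d-1)/2$ elements.

Let $\Omega'\subset\Omega$ be the disc $|z|\le|\pi|^{9/2}$. Let $U$ be the complement in $J$ of the open discs $|z|<|\pi|^{9/2}$. Then $U$ and the $\Omega'$ form an affinoid cover of $J$. We call the following affinoids \emph{regular}: $U$, the circles $U\cap\Omega'$, and the two ends $|X|=r$ and $|X|=r^p$ of $J$.

For $V\subset J$ put $\wt V=\varphi^{-\nu}(V)$. Here $\nu\ge m$ is so large that $D$ and the triangulation at $x$ are defined over $\wt J$. Embedding $\cO(V)$ by $\varphi^\nu$, we have
\[
\cO(\wt V)=\bigoplus_{\beta\in p^{-\nu}\Z/\Z}Z^\beta\cO(V),\qquad\gamma(Z^\beta)=Z^{\beta(1+q)}.
\]
Let $\cO(\wt V)'$ be the sum of the terms with $\beta\notin\Z$, and put $\partial_{kl}=\lambda_{kl}\gamma-1$.

\begin{lemma}\label{linear}
If $V$ is regular and $k\ne l$, then $\partial_{kl}$ is bijective on $\cO(\wt V)$. If $\Omega$ is a critical disc of type $(i,j,e)$, then:
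\begin{enumerate}
\item $\partial_{kk}$ is bijective on $\cO(\wt\Omega)'$;
\item $\partial_{kl}$ is bijective on $\cO(\wt\Omega)$ if $k\ne l$ and $\{k,l\}\ne\{i,j\}$;
\item $\partial_{ij}$ and $\partial_{ji}$ are injective on $\cO(\wt\Omega)$, and their images are complementary to the lines $LZ^{e/q}$ and $LZ^{-e/q-e}$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of these affinoids contains an open disc of radius $|\pi|^{9/2}$ around each of its points. By \eqref{move} and the Schwarz lemma, $\gamma-1$ has norm at most $|\pi|^5$ on $\cO(V)$ and on $\cO(\Omega)$.

Consider first the $\beta$ with denominator $qp^h$, where $h\ge1$. On the summand indexed by $\beta$, the operator $\partial_{kl}^{p^h}$ acts as $\lambda_{kl}^{p^h}Z^c\gamma^{p^h}-1$, with $c$ prime to $p$. Up to an operator of norm at most $|\pi|^5$, this is multiplication by $\lambda_{kl}^{p^h}Z^c-1$. That function has absolute value $|X|\ge r^p>|\pi|^5$, because $\tau^p<r^p$. So $\partial_{kl}^{p^h}$, and hence $\partial_{kl}$, is bijective on the sum of these summands.

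On the summand with $\beta=c/q$, the operator $\partial_{kl}$ is multiplication by $\lambda_{kl}Z^c-1$, again up to an operator of norm at most $|\pi|^5$. There are three cases.
\begin{itemize}
\item If $k=l$ and $q\nmid c$, this function has absolute value at least $\tau^{q/p}$ on $\Omega$.
\item If $k\ne l$ and $p\mid c$, it has absolute value $\tau$ on $J$.
\item If $k\ne l$ and $p\nmid c$, its absolute value is $|Z-\lambda_{kl}^{-1/c}|$. This is at least $|\pi|^{9/2}$ on a regular affinoid. By \eqref{separate} it is at least $\tau^{q/p}$ on $\Omega$, unless $(k,l,c)$ is $(i,j,e)$ or $(j,i,-e)$ modulo $q$.
\end{itemize}
In the two exceptional cases the function is $z$ or $-z/(1+z)$. Assertion (3) then follows from $\cO(\Omega)=L\oplus z\cO(\Omega)=LZ^{-e}\oplus z\cO(\Omega)$ and $|\pi|^5<|\pi|^4$.
\end{proof}

\subsection{Normal forms}

Put $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$. The next lemma is the usual approximation step of the Tate--Sen method.

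\begin{lemma}\label{normal}
Let $V$ be regular or a critical disc. Let $\mathcal C$ and $\mathcal N$ be closed subspaces of $\mathcal M=M_d(\cO(\wt V))$ such that
\[
\mathcal C\oplus\mathcal N\to\mathcal M,\qquad(Y,B)\mapsto B+Y\Lambda-\Lambda\gamma(Y)
\]
is bijective. Let $C\ge1$ bound the norm of its inverse. Suppose that $\mathcal B$ is a Banach $L$-algebra and that $A\in\mathcal B\hot\mathcal M$ satisfies $\|A-\Lambda\|<C^{-2}$. Then there is a unique $(Y,B)\in\mathcal B\hot(\mathcal C\oplus\mathcal N)$ of norm less than $C^{-1}$ with
\[
(1+Y)^{-1}A\,\gamma(1+Y)=\Lambda+B.
\]
Its norm is at most $C\|A-\Lambda\|$.
\end{lemma}

\begin{proof}
The equation reads $B+Y\Lambda-\Lambda\gamma(Y)=(A-\Lambda)\gamma(1+Y)-YB$. Apply the contraction principle on balls of radius between $C\|A-\Lambda\|$ and $C^{-1}$.
\end{proof}

By Lemma \ref{linear} this applies in two situations.
\begin{itemize}
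\item On a regular affinoid, take for $\mathcal C$ the strictly lower triangular matrices and for $\mathcal N$ the upper triangular matrices.
\item On a critical disc of type $(i,j,e)$, take for $\mathcal C$ the matrices with diagonal entries in $\cO(\wt\Omega)'$. Take for $\mathcal N$ the sum of the diagonal matrices over $\cO(\Omega)$ and the lines $LZ^{e/q}E_{ij}$ and $LZ^{-e/q-e}E_{ji}$.
\end{itemize}
Fix one constant $C$ for all of them.

We shrink $S$ by passing to Weierstrass domains around $x$, with their quotient norms. This preserves bounds already obtained, and makes any given element vanishing at $x$ as small as we wish.

Choose a basis of $D_x$ over $\wt J$ that is adapted to the triangulation and lifts the chosen bases of the $\cR(\delta_i)$. The matrix of $\gamma$ is upper triangular with diagonal $\Lambda$. Rescaling the basis by powers of $t$ makes its other entries arbitrarily small. After shrinking $S$, we lift this basis to a basis of $D$ over $S\times\wt J$ in which the matrix $A$ of $\gamma$ satisfies
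\[
\|A-\Lambda\|<C^{-2}|\pi|^5.
\]

Call a flag \emph{small} if it is the translate of the standard flag by some $1+Y$ with $\|Y\|<C^{-1}$. By Gaussian elimination we may take $Y$ strictly lower triangular. So for regular $V$ there is exactly one small $\gamma$-stable flag over $S\times\wt V$. The same holds over any closed subspace or point of $S$.

Let $\mathcal F$ be this flag over $S\times\wt U$. At $x$ it is the given triangulation. For $g\in\cG$ the flag $g\mathcal F$ is $\gamma$-stable and standard at $x$, so it equals $\mathcal F$ after shrinking $S$. Since $\cG/\gamma^{\Z_p}$ is finite, we may assume that $\mathcal F$ is $\cG$-stable. In the same way, we may assume that $\varphi$ matches the restrictions of $\mathcal F$ to the two ends of $\wt J$.

Let $\Omega\in\mathcal I$ have type $(i,j,e)$. Lemma \ref{normal} gives a \emph{normal basis} $v_1,\dots,v_d$ over $S\times\wt\Omega$, in which
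\begin{equation}\label{nf}
\begin{gathered}
\gamma(v_k)=a_kv_k\quad(k\ne i,j),\\
\gamma(v_i)=a_iv_i+b_\Omega Z^{-e/q-e}v_j,\qquad
\gamma(v_j)=c_\Omega Z^{e/q}v_i+a_jv_j.
\end{gathered}
\end{equation}
Here $a_k\in\cO(S)\langle\zeta\rangle$ and $b_\Omega,c_\Omega\in\cO(S)$. The elements $a_k-\lambda_k$, $b_\Omega$ and $c_\Omega$ have norm less than $C^{-1}|\pi|^5$. At $x$ the iteration stays within upper triangular matrices. So the normal basis is adapted to the triangulation at $x$, and $b_\Omega(x)=0$.

Put
\[
P=(1+z)a_i/\lambda_i,\qquad Q=a_j/\lambda_j,\qquad u_\Omega=b_\Omega c_\Omega/\lambda_j^2.
\]
The pair $(P,Q)$ has the form \eqref{PQ} over the unit ball of $\cO(S)$. Proposition \ref{riccati} gives functions $K_{\Omega,\ell}\in\cO(S)$. They vanish nowhere, and $K_{\Omega,p^h}\to0$ as $h\to\infty$.

Let $T\subset S$ be the closed subspace defined by the $N$ equations $b_\Omega=0$.

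\begin{proposition}\label{criterion}
The triangulation at $x$ extends to a filtration of $D|_T$ with graded pieces of rank one. Moreover, a point $y\in S$ is trianguline if for each $\Omega\in\mathcal I$ there is an $\ell\ge1$ with
\[
u_\Omega(y)+K_{\Omega,\ell}(y)=0.
\]
\end{proposition}

\begin{proof}
In both cases it suffices to extend $\mathcal F$, as a flag of subbundles, over $\wt{\Omega'}$ for each $\Omega\in\mathcal I$. Indeed, an extension is unique, so $\cG$ transports it to the other critical discs and the resulting flag on $\wt J$ is $\cG$-stable. Its pullbacks by the powers of $\varphi$ then glue to a triangulation.

Over $T$, the flag of the normal basis is small, and it is $\gamma$-stable by \eqref{nf}. So it agrees with $\mathcal F$ over the circle $U\cap\Omega'$.

Now specialize at $y$, and write $b$, $c$, $u$ for the values of $b_\Omega$, $c_\Omega$, $u_\Omega$. Let $w$ be the solution of \eqref{ric} given by Proposition \ref{riccati}(1). Put $v_i'=Z^{e/q}v_i$. By \eqref{nf},
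\[
\gamma(v_i')=\lambda_jPv_i'+bv_j,\qquad\gamma(v_j)=cv_i'+\lambda_jQv_j.
\]
For $v=bv_j-\lambda_jwv_i'$, equation \eqref{ric} gives
\[
\gamma(v)=\lambda_j\bigl(Q-\gamma(w)\bigr)bv_j+\lambda_j^2\bigl(u-P\gamma(w)\bigr)v_i'=\lambda_j\bigl(Q-\gamma(w)\bigr)v.
\]
Replacing $v_i$ by $v$ in the normal basis thus gives a $\gamma$-stable meromorphic flag. Since $\wt{\Omega'}$ is a smooth curve, it extends to a flag of subbundles. On $U\cap\Omega'$ we have $|w|=|\pi|^{9/2}$, so $|b/w|<C^{-1}$. The flag is therefore small there, and it agrees with $\mathcal F$.
\end{proof}

\subsection{Independence of the equations}

Let $\fn\subset\mathfrak b\subset\ad$ be the modules of strictly upper triangular, upper triangular and all endomorphisms of $D_x$. The weights are generic, so $\delta_i/\delta_j\notin\{1,\omega\}$ for $i\ne j$. By (B2) and (B3), the graded pieces of $\fn$ have no $H^0$ or $H^2$, and $h^1(\fn)=N$.

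\begin{lemma}\label{loc}
Restriction gives an isomorphism
\[
H^1(\fn)\longrightarrow\bigoplus_{\Omega\in\mathcal I}\fn(\wt\Omega)/(\gamma-1),
\]
and each summand on the right is a line.
\end{lemma}

\begin{proof}
By Lemma \ref{linear} and d\'evissage, $\gamma-1$ is bijective on $\fn(\wt V)$ for regular $V$, and is injective with one-dimensional cokernel on $\fn(\wt\Omega)$. It remains to prove injectivity of the displayed map.

Consider an extension of $\cR$ by $\fn$ in its kernel. Then $1$ has a unique $\gamma$-invariant lift over $\wt U$, and over $\wt\Omega$ for every critical disc. These lifts agree over the circles. By uniqueness, the glued section on $\wt J$ is $\cG$-invariant and compatible with $\varphi$. It extends to a splitting.
\end{proof}

\begin{proposition}\label{parameters}
There is a point $x'\in S$ at which the $N$ functions $u_\Omega$ vanish and form part of a system of parameters.
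\end{proposition}

\begin{proof}
We first bound $\dim_xT$. By Proposition \ref{criterion}, the completion of $T$ at $x$ maps to the deformation space of the $d$ characters $\delta_i$, which has dimension $d(n+1)$. A tangent vector to the fibre is a cocycle whose class in $H^1(\ad)$ comes from $H^1(\fn)$. The exact sequence
\[
0\to H^0(\mathfrak b)\to L^d\to H^1(\fn)\to H^1(\mathfrak b)
\]
shows that such classes form a space of dimension at most $N-d+h^0(\ad)$. The coboundaries have dimension $d^2-h^0(\ad)$. Hence
\[
\dim_xT\le d(n+1)+d^2+N-d=\dim S-N.
\]
After shrinking $S$ we may assume that $\dim T\le\dim S-N$. It now suffices to find $x'\in T$ at which no $c_\Omega$ vanishes, because near such a point $T$ is defined by the $u_\Omega$.

By Lemma \ref{loc} there is a class $\xi\in H^1(\fn)$ with nonzero restriction to each $\wt\Omega$. It defines a first order deformation of the triangulated module $D_x$ with constant graded pieces. The relevant groups $H^2$ vanish, so it extends to such a deformation over $L[[\epsilon]]$. This comes from a Galois deformation, and so from a map $\iota\colon\cO(S)\to L[[\epsilon]]$.

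We claim that $\iota(b_\Omega)=0$, and that the deformed flag is the flag of the normal basis. In the normal basis, write the deformed flag as the translate of the standard flag by $1+Y'$, with $Y'$ strictly lower triangular. Both $Y'$ and $\iota(b_\Omega)$ vanish modulo $\epsilon$. Suppose that they vanish modulo $\epsilon^h$, and let $A_0$ be the matrix \eqref{nf} at $x$. As the flag is $\gamma$-stable, the strictly lower triangular part of
\[
A_0\gamma(Y')-Y'A_0+\iota(b_\Omega)Z^{-e/q-e}E_{ji}
\]
vanishes modulo $\epsilon^{h+1}$. With $\Lambda$ in place of $A_0$, this linear function of $(Y',\iota(b_\Omega))$ is bounded below by $C^{-1}$. Since $\|A_0-\Lambda\|<C^{-1}$, it is still injective. The claim follows by induction.

If also $\iota(c_\Omega)=0$, then \eqref{nf} splits the deformed flag $\gamma$-equivariantly over $\wt\Omega$. The graded pieces are constant, so $\xi$ would restrict to zero on $\wt\Omega$. Thus $\iota$ factors through $\cO(T)$ and does not kill $\prod_\Omega c_\Omega$. This product is therefore not nilpotent in $\cO(T)$, and $x'$ exists.
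\end{proof}

\section{Zariski density}

Let $\mathbb B^M$ be the closed unit polydisc of dimension $M$.

\begin{lemma}\label{grid}
Let $(u_1,\dots,u_M)\colon S\to\mathbb B^M$ be a finite surjective map of affinoids, and let $N\le M$. For each $a\le N$, let $(k_{a,h})_h$ be a sequence of nowhere vanishing functions on $S$ that tends uniformly to $0$. Let $\mathcal S$ be the set of $y\in S$ such that, for each $a\le N$, one has $u_a(y)+k_{a,h}(y)=0$ for some $h$. Then the Zariski closure of $\mathcal S$ has dimension $M$.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being clear. Finiteness of a map of affinoids can be tested on reductions \cite[\S6.3.5]{BGR}. So for large $h$ the map $(u_1+k_{1,h},u_2,\dots,u_M)$ is finite, and it is surjective because $\dim S=M$. The zero locus $H_h$ of $u_1+k_{1,h}$ is then finite and surjective over $\mathbb B^{M-1}$. By induction, the closure of $\mathcal S$ contains an irreducible closed subset $W_h\subset H_h$ of dimension $M-1$.

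No point lies on infinitely many $H_h$. At such a point $u_1$ would vanish, and hence so would some $k_{1,h}$. Therefore infinitely many of the $W_h$ are distinct, and a closed set containing them all has dimension $M$.
\end{proof}

\begin{theorem}\label{accumulate}
Suppose that $x\in\fX$ has a triangulation with generic weights. In every affinoid neighbourhood $S$ of $x$, the Zariski closure of the trianguline points contains an irreducible component of $S$.
\end{theorem}

\begin{proof}
We must show that the closure has dimension $M=d^2(n+1)$, so we may shrink $S$ and enlarge $L$. Take $x'$ as in Proposition \ref{parameters}, and complete the $u_\Omega$ to a system of parameters at $x'$. The resulting map to affine $M$-space is quasi-finite at $x'$. It restricts to a finite map from an affinoid neighbourhood of $x'$ onto a small polydisc. After rescaling, Lemma \ref{grid} applies to the sequences $(K_{\Omega,p^h})_h$. By Proposition \ref{criterion} every point of $\mathcal S$ is trianguline.
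\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $f\in R$ vanishes at all trianguline points. By Proposition \ref{lift} and Theorem \ref{accumulate}, $f$ lies in a minimal prime of $\cO(S)$ for some affinoid open $S\subset\fX$. The map $R\to\cO(S)$ is flat, so $f$ lies in a minimal prime of $R$. As $\Spec R$ is irreducible, $f$ is nilpotent.
\end{proof}

\section{Density with fixed determinant}

We adapt the twisting argument of \cite[\S4]{BIP2}.

\begin{proof}[Proof of Theorem \ref{maindet}]
Let $W\cong\F[[y_0,\dots,y_n]]$ classify the deformations $\theta$ of the trivial character that are trivial on the torsion of $G_F^{\rm ab}$. Twisting defines a map $R\to R^1\hot_\F W$. On its closed fibre $\theta^d=1$, and $\theta$ determines the representation. So the map is finite.

Let $x\colon R\to\cO_L$ be trianguline. The group of principal units of $\overline L$ is uniquely divisible. Hence, after a finite extension of $L$, we can write $\det\rho_x/\det\rhobar=\theta^d$ for a point $\theta$ of $W$. Then $\rho_x\otimes\theta^{-1}$ is a trianguline point of $\Spec R^1$.

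Suppose that a nonzero $f\in R^1$ vanishes at all trianguline points. The image of $\Spec((R^1/f)\hot_\F W)$ in $\Spec R$ is closed, and we have just seen that it contains every trianguline point. Since $R^1$ is a domain, the dimension of this image is at most
\[
(d^2-1)(n+1)-1+(n+1)<\dim R.
\]
This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
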